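# The scaling limit of critical percolation on transitive expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that critical bond percolation on any sequence of vertex-transitive expanders has the scaling limit of the critical Erdős–Rényi graph, both for the component sizes and in the Gromov–Hausdorff–Prokhorov topology. Nothing is assumed about the degree or the girth. This follows from a general theorem that needs only a bounded triangle diagram and a uniform spectral gap for the matrix of connection probabilities. That theorem contains the results of Blanc-Renaudie, Broutin and Nachmias on the hypercube, and it also covers the nearest-neighbour torus in every dimension $d\ge 11$.

## 1 Introduction

### 1.1 Main results

Let $\lambda\in\mathbb R$ and list the components of the Erdős–Rényi graph $G(n,(1+\lambda n^{-1/3})/n)$ by decreasing size. Aldous [Ald] proved that their sizes, divided by $n^{2/3}$, converge to the sequence $\mathbf Z_\lambda$ of ordered excursion lengths of $W_t+\lambda t-t^2/2$ above its running minimum, where $W$ is a Brownian motion. Addario-Berry, Broutin and Goldschmidt [ABG] (see also [ABGM]) proved that, with distances divided by $n^{1/3}$, the components converge to a sequence $\mathbf M_\lambda$ of compact metric measure spaces.

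Blanc-Renaudie, Broutin and Nachmias [BBN] obtained both limits for the hypercube, and for a class of transitive graphs of diverging degree that includes expanders of logarithmic girth. We remove the conditions on degree and girth.

Throughout, $(G_n)$ is a sequence of finite, simple, connected, vertex-transitive graphs with degree $m$ and $V\to\infty$ vertices. The components of bond percolation on $G_n$, by decreasing size, are $\mathcal C_1,\mathcal C_2,\dots$

**Definition.** The sequence $(G_n)$ *has the Erdős–Rényi scaling limit* if there are $p_n\in(0,1)$ and deterministic $\alpha_n,\beta_n,\vartheta_n$, bounded away from $0$ and $\infty$, such that the following holds for every $\lambda\in\mathbb R$ and every
$$p=p_n\big(1+(\vartheta_n\lambda+o(1))V^{-1/3}\big).$$

1. The vector $\alpha_nV^{-2/3}(|\mathcal C_1|,|\mathcal C_2|,\dots)$ converges in distribution to $\mathbf Z_\lambda$ in $\ell^2$.
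2. With graph distances multiplied by $\beta_nV^{-1/3}$ and counting measures by $\alpha_nV^{-2/3}$, the sequence $(\mathcal C_i)_{i\ge1}$ converges in distribution to $\mathbf M_\lambda$ for the metric $(\sum_i d_{\rm GHP}(\cdot_i,\cdot_i)^4)^{1/4}$.

We say that it has *unit constants* if $\alpha_n=\beta_n=\vartheta_n=1$ is admissible. In that case $p$ may also be chosen as in [BBN], by matching the rescaled expected cluster size with that of the Erdős–Rényi graph.

The $G_n$ are *expanders* if the spectral gap of their simple random walk is bounded away from zero.

**Theorem 1.1.** *Every sequence of vertex-transitive expanders has the Erdős–Rényi scaling limit. If $m\to\infty$, it has unit constants.*

**Theorem 1.2.** *The nearest-neighbour tori $\mathbb Z_n^d$ have the Erdős–Rényi scaling limit for every fixed $d\ge11$. So do sufficiently spread-out tori for every fixed $d>6$.*

Theorem 1.1 uses a result from a recent preprint: the critical triangle diagram is finite on every infinite, connected, locally finite, nonamenable transitive graph [OAI, Theorem 1.1 and Corollary 1.3]. It enters only in Lemma 4.3, for local limits of bounded degree. It is not needed if the degree or the girth tends to infinity, however slowly, and Theorems 1.2 and 1.3 do not use it.

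### 1.2 Background

Borgs, Chayes, van der Hofstad, Slade and Spencer [BCHSS] showed that a small triangle diagram on a finite transitive graph gives critical components of order $V^{2/3}$. Benjamini [Ben] had suggested this order for expanders. Nachmias [Nac] proved it for transitive expanders whose girth is a sufficiently large multiple of $\log V$. Van der Hofstad and Nachmias [HN] introduced the random walk conditions for high-degree graphs under which [BBN] identified the scaling limit. For general transitive expanders, even the order $V^{2/3}$ appears to be new.

The method of [BBN] does not apply in bounded degree. Blanc-Renaudie and Nachmias [BN] later proved convergence of the component sizes on the torus, for $d$ sufficiently large and for spread-out models with $d>6$. They also announced the metric limit in that setting. Their result shows in addition that the constants converge and that the window is centred at $p_c(\mathbb Z^d)$, which Theorem 1.2 does not address. On the infinite lattice, the scaling limit of large critical clusters was obtained by Blanc-Renaudie and Hutchcroft [BH].

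### 1.3 Other underlying graphs

The matrix $T_p(x,y)=\mathbb P_p(x\leftrightarrow y)$ is positive semidefinite. Its largest eigenvalue is the expected cluster size $\chi_p$. Let $\Lambda_p$ be its second largest eigenvalue, and let $\nabla_p=T_p^3(x,x)$ be the triangle diagram.

**Theorem 1.3.** *Suppose that there are constants $K,\varepsilon_0,\gamma>0$ and a sequence $\delta_n\to0$ such that, for all large $n$:*

- **(T)** *$\nabla_p\le K$ whenever $\chi_p\le\varepsilon_0V^{1/3}$;*
- **(G)** *$\Lambda_p\le(1-\gamma)\chi_p$ whenever $\delta_nV^{1/3}\le\chi_p\le\varepsilon_0V^{1/3}$.*

*Then $(G_n)$ has the Erdős–Rényi scaling limit. If moreover $\nabla_p\to1$ whenever $\chi_p=o(V^{1/3})$, it has unit constants.*

There is no small parameter here: $K$ may be large and $\gamma$ small. Section 4 verifies the hypotheses for expanders, which gives Theorem 1.1.

*Proof of Theorem 1.2 from Theorem 1.3.* We use the plateau estimates of [HMS, Theorem 1.3 and its corollaries]. Write $p_c=p_c(\mathbb Z^d)$.

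For $p=p_c+O(V^{-1/3})$ they give $T_p(0,x)\asymp(1+|x|)^{2-d}+V^{-2/3}$. Hence $\chi_p\asymp V^{1/3}$ and $\nabla_p=O(1)$, which is (T).

They also give $\chi_p\le C/(p_c-p)$, and $T_p(x,y)\ge c\chi_p/V$ for
$$p_c-A_1V^{-2/d}\le p\le p_c-A_2V^{-1/3}.$$
The lower bound is stated there beyond a fixed distance, and it is trivial within that distance. It implies $\Lambda_p\le(1-c)\chi_p$. Since $2/d<1/3$, (G) follows for small $\varepsilon_0$. ∎

**Remark 1.4.** Theorem 1.3 contains Theorems 1.1–1.3 of [BBN]. Under their assumptions [BBN, Section 2.2], one has $\nabla_p\le1+o(1)+C\chi_p^3/V$. Also $T_p(x,y)\le(1+o(1))\chi_p/V+S(x,y)$, where $S\ge0$ is symmetric with row sums $O(V^{1/15})$. The difference of the two sides is nonnegative with row sums $o(\chi_p)+O(V^{1/15})$. So $\Lambda_p\le o(\chi_p)+O(V^{1/15})$.

**Remark 1.5.** Condition (G) cannot be dropped. Two copies of $K_n$ joined by a perfect matching satisfy (T), because $T_p(x,y)\le C\chi_p/n$ for $x\ne y$. Only $O_{\mathbb P}(1)$ matching edges are open in the window, so the limit consists of two independent Erdős–Rényi limits. The ratio of its two largest masses tends to $1$, rather than $0$, as $\lambda\to\infty$.

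We do not know whether (G) always follows from (T) when the random walk has relaxation time $o(V^{1/3})$.

### 1.4 Outline of the proof and organization

As in [BBN], we freeze the clusters slightly below the window and compare their coalescence with Aldous' multiplicative graph. The number of edges between two large clusters must therefore be proportional to the product of their sizes. In [BBN] this comes from a second moment computation that needs a small triangle diagram. In [BN] it comes from a spectral contraction argument on the torus.

We use convexity instead. Give each vertex a weight, and consider the mean weight of each cluster. Mergers average these means, so a bounded convex energy decreases, and at most scales it hardly moves. At such a scale, adjacent clusters have nearly equal means. Hutchcroft's last-exit decomposition [Hut], applied at both ends of a path, extends this to pairs of clusters weighted by $T_p$. This averaging principle (Section 3) is a finite relative of the indistinguishability theorem of Lyons and Schramm [LS].

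We apply it twice. In Section 4 the weight is an eigenvector of $T_p$. This improves (G) to $\Lambda_p=o(\chi_p)$, and a bootstrap then gives (T) for expanders. In Section 5 the weight counts edges to a fixed large cluster, and we obtain multiplicativity. Section 6 deduces the scaling limit with random constants and then shows that they are deterministic.

### 1.5 Table of notations

| Symbol | Meaning |
|---|---|
| $L$ | $V^{1/3}$ |
| $P$ | transition matrix of simple random walk |
| $X(a,b)$, $f(a)$ | $\sum_{x\in a,y\in b}X(x,y)$ and $\sum_{x\in a}f(x)$ |
| $\operatorname{tr}$ | the trace divided by $V$ |
| $\mathfrak C_t$, $\mathcal K_t(x)$ | the set of clusters, and the cluster of $x$, at time $t$ |
| $d_t$, $\mathcal B_t(x,R)$, $\partial\mathcal B_t(x,R)$ | open graph distance, its balls and its spheres |
| $\nabla_t$, $\square_t$ | $\operatorname{tr}T_t^3$ and $\operatorname{tr}T_t^4$ |
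| $T_t^\perp$ | the matrix $T_t(x,y)-\chi_t/V$, whose norm is $\Lambda_t$ |
| $\mathbb E^B$, $T_t^B$ | expectation and connection matrix after deleting the vertex set $B$ |

Unless indicated otherwise, sums over pairs are over ordered pairs, and $\|\cdot\|$ is the $\ell^2$ norm.

## 2 Preliminaries

### 2.1 Topological notions and multiplicative graphs

We use the conventions of [BBN, Section 2.1]. Gromov–Prokhorov (GP) convergence means convergence of the total masses and of the distance matrices of i.i.d. samples. It implies GHP convergence if the limit measure has full support and, for each $\delta>0$, the least mass of a $\delta$-ball is bounded below in probability. This holds jointly for finitely many spaces ([ALW], [BBN, Lemma 2.2]).

The measures of $\mathbf M_\lambda$ are nonatomic and have full support. Their masses $\mathbf Z_\lambda$ are positive and distinct. The largest mass tends in probability to $0$ as $\lambda\to-\infty$, and to $\infty$ as $\lambda\to\infty$.

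Given weights $x_a>0$ and $q>0$, the *multiplicative graph* joins each pair $a\neq b$ by an independent Poisson$(qx_ax_b)$ number of edges. Put $\sigma_j=\sum_ax_a^j$.

**Theorem 2.1** ([Ald, Proposition 4], [BBSW, Theorem 3.2]; see [BBN, Section 3]). *Suppose that $\sigma_2\to0$ and that, for some $\eta_0,r_0>0$,*
$$\frac{\sigma_3}{\sigma_2^3}\to1,\qquad q-\frac1{\sigma_2}\to\lambda,\qquad\frac{\max x_a}{\sigma_2^{3/2+\eta_0}}\to0,\qquad\frac{\sigma_2^{r_0}}{\min x_a}\to0.$$
*Then the ordered component weights converge to $\mathbf Z_\lambda$ in $\ell^2$. With distances multiplied by $\sigma_2$, the weighted components converge to $\mathbf M_\lambda$ in the product GHP topology.*

### 2.2 Percolation

Each edge carries a Poisson clock of rate $1/m$ and opens at its first ring. Time $t$ corresponds to $p(t)=1-e^{-t/m}$, and from now on we index everything by $t$. Two clusters $a,b$ merge at rate $P(a,b)$. We have
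$$\langle f,T_tf\rangle=\mathbb E\sum_{a\in\mathfrak C_t}f(a)^2 .$$

The BK inequality, the tree-graph inequalities [AN] and Russo's formula give the following standard bounds:
$$0\le(T_t-T_t^B)(x,y)\le\sum_{z\in B}T_t(x,z)T_t(z,y),\tag{2.1}$$
$$\mathbb E\sum_{a\in\mathfrak C_t}|a|\mathbf 1_a(x)\mathbf 1_a(y)\le\chi_tT_t^2(x,y),\qquad\mathbb E|\mathcal K_t(x)|^j\le C_j\chi_t^{2j-1},\tag{2.2}$$
$$\sum_y\mathbb E[d_t(x,y)^j;\,x\leftrightarrow y]\le j!\,\chi_t^{j+1},\tag{2.3}$$
$$\dot T_t\le T_tPT_t\ \text{ entrywise},\qquad\dot\chi_t\le\chi_t^2.\tag{2.4}$$

Given that certain sets are clusters, the rest of the configuration is percolation on their complement, which is dominated by percolation on $G_n$. We call this *domination*. For example, if each $f_x\ge0$ is an increasing function of the open cluster of $x$, then $\mathbb E[f_xf_y;x\not\leftrightarrow y]\le\mathbb Ef_x\,\mathbb Ef_y$. Hence
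$$\operatorname{Var}\sum_xf_x\le\mathbb E\sum_{a\in\mathfrak C_t}\Big(\sum_{x\in a}f_x\Big)^2.\tag{2.5}$$

For $s\le t$, put $g(s,t)=1+(t-s)\chi_t$. A path that leaves an $s$-cluster for the last time uses an edge that rang in $(s,t]$. By BK,
$$\begin{aligned}\mathbb E\big[|\mathcal K_t(a)|\ \big|\ a\in\mathfrak C_s\big]&\le g(s,t)|a|,\\ \mathbb E\big[|\mathcal K_t(a)||\mathcal K_t(a')|;\ \mathcal K_t(a)\ne\mathcal K_t(a')\ \big|\ a,a'\in\mathfrak C_s\big]&\le g(s,t)^2|a||a'|.\end{aligned}\tag{2.6}$$
The bounds (2.2), (2.3) and (2.6) also hold under $\mathbb E^B$, with the same right-hand sides.

For a $t$-cluster $A$, Cauchy–Schwarz gives $f(A)^2\le|A|\sum_{a\subset A}f(a)^2/|a|$, where the sum is over $s$-clusters. With (2.6) this yields
$$\langle f,T_tf\rangle\le g(s,t)\langle f,T_sf\rangle\qquad\text{for all }f.\tag{2.7}$$

The next lemma comes from [Hut], whose setting of countable unimodular transitive graphs includes finite ones.

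**Lemma 2.2.** *Let $0<s\le t$.*

1. *If $\chi_t\ge\nabla_t$, then $\dot\chi_t\ge(\chi_t-\nabla_t)^2/(3t^2\nabla_t^2)$.*
2. *$\mathbb P(|\mathcal K_t(x)|\ge k)\le(2/k+4(t-s)^2/s)\chi_s$.*
3. *With $h_a=T_t\mathbf 1_a$, we have $\mathbb E\big[|\mathcal K_s(x)|\,h_{\mathcal K_s(x)}(x)^2\big]\le3\nabla_t^2\chi_s$.*

*Proof.* Parts 1 and 2 follow from [Hut, Theorems 1.1 and 1.3]. For part 3, the four-point tree-graph inequality bounds the expectation by $\chi_s(2S_1+S_2)$, where
$$S_1=\sum_yT_t(x,y)T_t^2(x,y)T_t^3(x,y),\qquad S_2=\sum_yT_t^2(x,y)^3.$$
By [Hut, Section 1.3], $S_2\le S_1\le\nabla_t^2$. ∎

**Lemma 2.3.** *For every $K$ there is $K_1$ such that, if $\nabla_t\le K$ and $\chi_t\ge K_1$, then $1/2\le t\le K_1$ and $\dot\chi_t\ge\chi_t^2/K_1$. Consequently, if also $s\le t$ and $\chi_s\ge K_1$, then*
$$\chi_s^{-1}-\chi_t^{-1}\le t-s\le K_1(\chi_s^{-1}-\chi_t^{-1}),\qquad g(s,t)\le K_1\chi_t/\chi_s.\tag{2.8}$$

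*Proof.* By (2.4), $t\ge1-1/\chi_t$. While $\chi\ge2K$ and $\nabla\le K$, Lemma 2.2 gives $\dot\chi\ge\chi^2/(12K^2t^2)$. It therefore suffices to bound $t$ from above.

Suppose that $u\ge1$ satisfies $\chi_u\ge24K^2u$. If $t>u$, integration gives $1/u-1/t\le1/(2u)$, so $t\le2u$.

Such a $u$, bounded in terms of $K$, exists once $V$ is large, and $V\ge\chi_t\ge K_1$. If $m\ge m_0(K)$, take $u=2$: comparison with a supercritical branching process gives $\chi_2\ge cm$. Otherwise $1-p(u)\le e^{-u/m_0}$. For large $u$, a fixed subtree with $\lceil48K^2u\rceil$ vertices is then open with probability at least $1/2$. ∎

### 2.3 The critical window

Assume (T). Let $t(\varepsilon)$ be the time at which $\chi=\varepsilon L$, and put $t_0=t(\varepsilon_0)$. A sequence $t$ is *in the window* if $t-t_0=O(1/L)$. By (2.8), this includes $t(\varepsilon)$ for each fixed $\varepsilon\le\varepsilon_0$.

**Lemma 2.4.** *Assume (T) and fix $A$. The following hold for large $n$, uniformly in $t\le t_0+A/L$.*

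- (a) *$\mathbb P(|\mathcal K_t(x)|\ge k)\le C/\sqrt k$. Hence $\mathbb E^B[|\mathcal K_t(x)|;|\mathcal K_t(x)|\le k]\le C\sqrt k$ for every $B$.*
- (b) *$\mathbb E|\mathcal B_t(x,R)|\le CR$ for $1\le R\le2L$.*
- (c) *$\chi_t\le CL$ and $\nabla_t\le C$. If $t\ge t_0-A/L$, then $\chi_t\ge L/C$.*
- (d) *For each $\zeta>0$ there is $\eta>0$ such that, with probability at least $1-\zeta$, every ball with $R\le L$ and $\partial\mathcal B_t(x,R)\ne\emptyset$ has $|\mathcal B_t(x,R)|\ge\eta(R/L)^{5/2}L^2$.*

*Proof.* For $1\le R\le2L$, let $s$ be the least of $t$, $t_0$ and the time at which $\chi=K_1R$. Then $\chi_s\le K_1R$. Either $s=t$, or $s\ge1/2$ and $t-s\le C/R$. A $t$-open path of length at most $R$ is $s$-open with conditional probability at least $(s/t)^R\ge c$, which gives (b). Lemma 2.2(2), with $R=\sqrt k$, gives (a) for $k\le L^2$.

Let $\Gamma(R)$ be the supremum of $\mathbb P(\partial\mathcal B_t(x,R)\ne\emptyset)$ over all subgraphs of $G_n$. We use the recursion of [KN, Section 3]. A cluster with at most $\delta9^j$ vertices has a level between $3^{j-1}$ and $2\cdot3^{j-1}$ with at most $\delta3^{j+1}$ vertices. Exploring up to the first such level gives
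$$\Gamma(3^j)\le\delta3^{j+1}\Gamma(3^{j-1})^2+C\delta^{-1/2}3^{-j}.$$
For small $\delta$, induction gives $\Gamma(3^j)\le\delta^{-3/4}3^{-j}$. So $\Gamma(R)\le C/R$ for $R\le L$.

Exploring the balls of radius $R=\lfloor L\rfloor$ around two vertices in turn, we get
$$\chi_t\le\mathbb E|\mathcal B_t(x,2R)|+V\Gamma(R)^2\le CL.$$
Markov's inequality now gives (a) for $k>L^2$. The rest of (c) follows from (2.7) and (2.4).

Part (d) is the analogue of [BBN, Proposition 5.1]. If $|\mathcal B_t(x,R)|\le M$, at least $R/4$ of the levels beyond $R/2$ have at most $4M/R$ vertices. From such a level, the exploration dies within $CM/R$ further levels with probability at least $1/2$. As in [NP, Lemma 6.2], this gives
$$\mathbb P\big(\partial\mathcal B_t(x,R)\ne\emptyset,\ |\mathcal B_t(x,R)|\le M\big)\le CR^{-1}e^{-cR^2/M}.$$

Put $J=\lfloor\log_2L\rfloor$, $R_j=2^{J-j}$ and $M_j=\eta2^{-5j/2}L^2$, so that $M_J<1$. Suppose that this event occurs for $(x,R_j,M_j)$, with $j$ maximal for that $x$. Then $\mathcal B_t(x,R_{j+1})$ has more than $M_{j+1}$ vertices $y$, and the event occurs for every $(y,R_{j+1},M_j)$. By Markov's inequality, the total probability is at most
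$$C\sum_{j\ge0}\eta^{-1}2^{7j/2}\exp(-c2^{j/2}/\eta),$$
which tends to $0$ with $\eta$. Passing from dyadic to general $R$ changes $\eta$ by a constant factor. ∎

## 3 Averages over clusters

Fix a vertex set $B$, and a function $w$ from its complement to a Euclidean space with $\sum_x|w(x)|\le V$. Put
$$\phi(a)=\frac{w(a)}{|a|},\qquad\psi(a,a')=\min\{1,|\phi(a)-\phi(a')|\},$$
$$I_s=\frac1{V\chi_s^3}\,\mathbb E^B\sum_{a\ne a'\in\mathfrak C_s}|a||a'|\,T_s(a,a')\,\psi(a,a').$$
Here $T_s$ and $\chi_s$ still refer to the whole graph. Given a time $r$ and a number $\ell$, let $\operatorname{Av}$ denote the average over $s$ for which $\log(\chi_r/\chi_s)$ is uniform on $[1,\ell+1]$.

**Proposition 3.1.** *For all $K,\zeta>0$ there is $\ell_0(K,\zeta)$ with the following property. If $\ell\ge\ell_0$, $\nabla_r\le K$, $\chi_r\ge e^{2\ell}$ and $\chi_r|B|\le V/\ell$, then*
$$\operatorname{Av}I_s\le\zeta\qquad\text{and}\qquad\operatorname{Av}(\square_s/\chi_s)\le\zeta.$$

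In this section $C$ depends only on $K$, and $c_M>0$ only on $K$ and $M$. The notation $o(1)$ refers to $\ell\to\infty$, uniformly for fixed $K$. By Lemma 2.3, the times $s$ in the average satisfy $1/2\le s<r\le C$ and $r-s\ge1/(2\chi_s)$.

We use two measures, one on clusters and one on adjacent pairs:
$$\nu_s(f)=\frac1{V\chi_s}\mathbb E^B\sum_{a\in\mathfrak C_s}|a|^2f(a),\qquad\mu_s(f)=\frac1{V\chi_s^2}\mathbb E^B\sum_{a\ne b\in\mathfrak C_s}|a|P(a,b)|b|\,f(a,b).$$
By domination, both marginals of $\mu_s$ are at most $\nu_s$. Also $\nu_s(1)\le1$ and $\nu_s(|\phi|)\le1$.

### 3.1 Most clusters keep growing

Let $y_s(a)=\mathbb E^B[|\mathcal K_r(a)|\mid a\in\mathfrak C_s]$. We first show that (2.6) is usually sharp up to a constant.

**Lemma 3.2.** *For each $M\ge1$ there is $c_M$ such that the set $\mathcal E=\{a:y_s(a)<c_M|a|\chi_r/\chi_s\}$ satisfies*
$$\nu_s(\mathcal E)\le C/M+o(1),\qquad\mu_s(a\cup b\in\mathcal E)\le3\,\nu_s(\mathcal E)^{1/2}.$$

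*Proof.* Put
$$\varphi_a(u)=\sum_{v,z}P(u,v)T_r^{B\cup a}(v,z)\le\chi_r,\qquad Y(a)=\sum_{u\in a}\varphi_a(u).$$
An $r$-cluster $b$ of the graph with $B\cup a$ deleted is joined to $a$ with probability $1-e^{-(r-s)P(a,b)}$. Use $1-e^{-z}\ge z-z^2$ and (2.2). For every $0\le\tau\le1/(2\chi_s)$ we obtain
$$y_s(a)\ge\tau Y(a)-\tau^2\chi_r\|T_rP\mathbf 1_a\|^2.\tag{3.1}$$
By (2.2) and Hölder's inequality for traces,
$$\nu_s\big(\|T_rP\mathbf 1_a\|^2/|a|\big)\le\operatorname{tr}(T_s^2PT_r^2P)\le\chi_s\operatorname{tr}(T_sPT_r^2P)\le K\chi_s.\tag{3.2}$$

To bound $Y(a)$ from below we follow [Hut, Section 2]. Let $h_a=T_r\mathbf 1_a$ and $\chi_r^B(u)=\sum_zT_r^B(u,z)$. Split a path starting in $a$ at its last exit from $a$. Applying BK and summing over both endpoints gives
$$\sum_{u\in a}\chi_r^B(u)\le\sum_{u\in a}h_a(u)\big(1+r\varphi_a(u)\big).$$
Since $h\le M+h^2/M$, it follows that
$$1\le\frac{rMY(a)}{|a|\chi_r}+e(a),\qquad e(a)=\frac1{|a|}\sum_{u\in a}\Big(1-\frac{\chi_r^B(u)}{\chi_r}+\frac{h_a(u)}{\chi_r}+\frac{rh_a(u)^2}M\Big).$$
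Note that $h_a\ge1$ on $a$. By (2.1) and Lemma 2.2(3),
$$\nu_s(e)\le\chi_r|B|/V+C/\chi_r+C/M.$$

Thus, outside a set of $\nu_s$-measure $C/M+o(1)$, we have both $Y(a)\ge|a|\chi_r/(2rM)$ and, by (3.2), $\|T_rP\mathbf 1_a\|^2\le M|a|\chi_s$. Taking $\tau=1/(4rM^2\chi_s)$ in (3.1) proves the first claim.

For the second claim, open the edge between $a$ and $b$ that is counted by $P(a,b)$. This multiplies the weight of the configuration by $p/(1-p)\ge s/m$. The edge becomes pivotal for every pair in $a\times b$. A connected pair $x,y$ has at most $d_s(x,y)$ pivotal edges, so
$$\mu_s(a\cup b\in\mathcal E)\le\frac1{sV\chi_s^2}\,\mathbb E^B\sum_{a\in\mathfrak C_s\cap\mathcal E}\ \sum_{x,y\in a}d_s(x,y).$$
By Cauchy–Schwarz and (2.3), this is at most $s^{-1}(2\nu_s(\mathcal E))^{1/2}$. ∎

### 3.2 Adjacent clusters have similar averages

**Lemma 3.3.** $\operatorname{Av}\mu_s(\psi)=o(1)$.

*Proof.* Let $\Phi(z)=\sqrt{1+|z|^2}$ and, for $s\le r$,
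$$U(s)=\frac1{V\chi_r}\mathbb E^B\sum_{a\in\mathfrak C_s}|a|\,\Phi(\phi(a))\,|\mathcal K_r(a)|.$$
Since $|a|\Phi(\phi(a))\le\sum_{x\in a}(1+|w(x)|)$, we have $0\le U\le2$.

When $a$ and $b$ merge, the sum drops by $D(a,b)|\mathcal K_r(a\cup b)|$, where
$$D(a,b)=|a|\Phi(\phi(a))+|b|\Phi(\phi(b))-|a\cup b|\Phi(\phi(a\cup b))\ge0.$$
The Mecke formula for the clocks therefore gives
$$-U'(s)=\frac1{2V\chi_r}\mathbb E^B\sum_{a\ne b\in\mathfrak C_s}P(a,b)\,D(a,b)\,y_s(a\cup b).$$

Call $(a,b)$ good if $|\phi(a)|,|\phi(b)|\le M$ and $a\cup b\notin\mathcal E$. By Lemma 3.2, the other pairs have $\mu_s$-measure at most $CM^{-1/2}+o(1)$.

On the ball of radius $M$, the Hessian of $\Phi$ is at least $(1+M^2)^{-3/2}$ times the identity, in every dimension. So a good pair has
$$D(a,b)\ge c_M\frac{|a||b|}{|a\cup b|}\psi(a,b)^2.$$
It follows that $-U'(s)\ge c_M\chi_s\,\mu_s(\psi^2\mathbf 1_{\rm good})$. By (2.4), $d\log\chi_s\le\chi_s\,ds$. Integrating gives
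$$\operatorname{Av}\mu_s(\psi^2)\le\frac2{c_M\ell}+CM^{-1/2}+o(1).$$
Let $\ell\to\infty$ and then $M\to\infty$, and apply Cauchy–Schwarz. ∎

### 3.3 Proof of Proposition 3.1

We omit the subscript $s$, and now write $h_a=T\mathbf 1_a$. Let $a,a'$ be disjoint sets. Any path from $a$ to $a'$ contains a subpath from $a$ to $a'$ whose interior avoids both sets. By BK,
$$T^B(a,a')\le\sum_{u\in a,\,u'\in a'}h_a(u)W(u,u')h_{a'}(u'),\qquad W=sP+s^2PT^{B\cup a\cup a'}P.$$
The matrix $W$ is at most $\overline W=sP+s^2PTP$, whose row sums are at most $C\chi$. Hence
$$T(a,a')\le(T-T^B)(a,a')+\frac1M\sum_{u\in a,\,u'\in a'}h_a(u)^2\,\overline W(u,u')\,h_{a'}(u')^2+MW(a,a').$$

Insert this into $I_s$. By domination and (2.1), the first term contributes at most $\chi|B|/V$. By domination and Lemma 2.2(3), the second contributes at most $C/M$. For the third, note that
$$W(a,a')=sP(a,a')+s^2\,\mathbb E^B\Big[\sum_{b\in\mathfrak C_s\setminus\{a,a'\}}P(a,b)P(b,a')\ \Big|\ a,a'\in\mathfrak C_s\Big].$$
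Use $\psi(a,a')\le\psi(a,b)+\psi(b,a')$. Given $a$ and $b$, the sum $\sum_{a'}P(b,a')|a'|$ has mean at most $\chi|b|$, and the other term is symmetric. Altogether,
$$I_s\le\frac1\ell+\frac CM+CM\Big(\frac1{\chi_s}+\mu_s(\psi)\Big).$$
Lemma 3.3 now gives $\operatorname{Av}I_s=o(1)$.

For the second assertion, define $u<s$ by $\chi_u=\chi_s/\ell$, and let $X=T_s-T_u$. All entries involved are nonnegative, so $\operatorname{tr}(XT_sX)\le\nabla_s-\nabla_u$. Since $T_s^2=T_sX+T_sT_u$,
$$\square_s\le2\operatorname{tr}(XT_s^2X)+2\operatorname{tr}(T_s^2T_u^2)\le2\chi_s(\nabla_s-\nabla_u)+2K\chi_u.$$
The triangle diagram is increasing and at most $K$. Therefore $\operatorname{Av}(\square_s/\chi_s)\le2K(1+\log\ell)/\ell$. ∎

## 4 The spectral gap and the triangle condition

### 4.1 Improving the gap

**Proposition 4.1.** *For all $K,\gamma,\zeta>0$, the following holds for large $\ell$. Suppose that $\nabla_t\le K$, that $\chi_t\ge e^{2\ell}$, and that $\Lambda_s\le(1-\gamma)\chi_s$ whenever $e^{-\ell-1}\chi_t\le\chi_s\le\chi_t$. Then $\Lambda_t\le\zeta\chi_t$.*

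*Proof.* Let $f\perp\mathbf 1$ be a unit eigenvector of $T_t$ with eigenvalue $\Lambda_t$. Put
$$w(x)=\sqrt{V/|\mathrm{Aut}(G_n)|}\ \big(f(\sigma x)\big)_{\sigma\in\mathrm{Aut}(G_n)}.$$
Then $|w(x)|=1$. For every automorphism-invariant matrix $X$,
$$\frac1V\sum_{x,y}X(x,y)\,w(x)\cdot w(y)=\langle f,Xf\rangle.$$

Apply Proposition 3.1 with $B=\emptyset$ and $r=t$. It provides $s$ with $I_s+\square_s/\chi_s\le\zeta'$, where $\zeta'$ is as small as we wish. Omit the subscript $s$, and write $Q=T/\chi$ and $h_a=T\mathbf 1_a$.

Fix a set $a$ and a vertex $y$. Put
$$v=\phi(a)-Qw(y),\qquad q(z)=2v\cdot(\phi(a)-w(z))-|v|^2.$$
For every set $a'$ we have $\sum_{z\in a'}q(z)\le|a'||\phi(a)-\phi(a')|^2$. In particular $q\le4$. Also $\sum_zT(y,z)q(z)=\chi|v|^2$. By (2.1),
$$\mathbb E\big[|\mathcal K(y)|\,|\phi(a)-\phi(\mathcal K(y))|^2\ \big|\ a\in\mathfrak C\big]\ge\sum_zT^a(y,z)q(z)\ge\chi|v|^2-4\chi h_a(y).$$

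Multiply by $|a|h_a(y)$, sum over $y$ and the clusters $a$, and take expectations. Since $|\phi(a)-\phi(a')|^2\le4\psi(a,a')$, (2.2) gives
$$4I_s+\frac{4\square_s}{\chi_s}\ge\frac1{V\chi^2}\,\mathbb E\sum_a|a|\sum_yh_a(y)\,|\phi(a)-Qw(y)|^2=\langle f,(Q-2Q^3+Q^2)f\rangle.$$

The polynomial equals $Q(1-Q)(1+2Q)$, and the spectrum of $Q$ on $\mathbf 1^\perp$ lies in $[0,1-\gamma]$. Thus $\langle f,T_sf\rangle\le4\zeta'\chi_s/\gamma$. By (2.7) and (2.8), $\Lambda_t\le4K_1\zeta'\chi_t/\gamma$. ∎

Under (T) and (G), apply this at time $t_0-A/L$, and then use (2.7) and Lemma 2.4(c). For every fixed $A$, uniformly in $|t-t_0|\le A/L$, we obtain
$$\Lambda_t=o(L),\qquad\operatorname{tr}(T_t^\perp)^4\le\Lambda_t\nabla_t=o(L).\tag{4.1}$$

### 4.2 Expanders: proof of Theorem 1.1 from Theorem 1.3

Suppose that $P$ has spectral gap at least $\gamma$. The next lemma gives (G).

**Lemma 4.2.** *For all $s\ge1/2$ we have $\Lambda_s\le(1-\gamma/5)\chi_s$.*

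*Proof.* Let $x\ne y$, and let $b$ be the cluster of $y$ after deleting $x$. Since $P(x,b)\le1$,
$$T(x,y)=\mathbb E\big[1-e^{-sP(x,b)}\big]\ge\tfrac13(PT^{\{x\}})(x,y)\ge\tfrac13\big((PT)(x,y)-T(x,y)\big).$$
So $PT\le4T$ entrywise. With $Q=T/\chi$ we may therefore write
$$Q=\tfrac25\cdot\tfrac{I+P}2\,Q+\tfrac35Q',$$
where $Q'$ is doubly stochastic. On $\mathbf 1^\perp$, the norm of $(I+P)/2$ is at most $1-\gamma/2$. ∎

If (T) failed, there would be a subsequence with $\nabla_{t(1/j)}>j$ at its $j$th term, and no further subsequence would satisfy (T). To prove (T) we may therefore pass to a subsequence. We assume that either $m\to\infty$, or $m$ is constant and $G_n$ converges locally to a transitive graph $G_\infty$.

Let $s_M$ be the time at which $\chi=M$.

**Lemma 4.3.** *There is $K_0<\infty$ such that $\limsup_n\nabla_{s_M}\le K_0$ for every fixed $M$. If $m\to\infty$, one can take $K_0=1$.*

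*Proof.* If $m\to\infty$, then $s_M\le2$ for large $n$. So $T(x,y)\le2(PT)(x,y)\le2M/m$ for $x\ne y$, and $\nabla_{s_M}\le1+O(M^3/m)$.

Otherwise, edge expansion passes to the local limit, so $G_\infty$ is nonamenable. By [OAI], its critical triangle diagram $K_0$ is finite. By Fatou's lemma, $G_\infty$ has expected cluster size at most $M$ at any limit point of $p(s_M)$. Such limit points are therefore at most $p_c(G_\infty)$.

By (2.2), connections in clusters larger than $R$ contribute at most $M^3/R$ to a row sum of $T$. They contribute at most $3M^5/R$ to the triangle. What remains is a local quantity whose limit superior is at most $K_0$. Let $R\to\infty$. ∎

Put $K=K_0+2$, and let $t^*$ be the time at which $\nabla=K$. For each fixed $M$ we have $t^*>s_M$ for large $n$.

By Proposition 4.1 and Lemma 4.2, there is $M_1=M_1(K,\gamma)\ge K_1$ such that $\Lambda_t\le\chi_t/(8K_1)$ on $[s_{M_1},t^*]$. By (2.4), and because $T$ is positive semidefinite,
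$$\dot\square\le4\operatorname{tr}(T^5P)\le4\Lambda\,\square+4\chi^5/V,\qquad\dot\nabla\le3\operatorname{tr}(T^4P)\le3\,\square.$$
On this interval $\dot\chi\ge\chi^2/K_1$, so
$$\frac{d\,\square}{d\chi}\le\frac{\square}{2\chi}+\frac{4K_1\chi^3}V.$$
Starting from $\square_{s_{M_1}}\le KM_1$, we get $\square\le C(\chi^{1/2}+\chi^4/V)$. Integrating $d\nabla/d\chi\le3K_1\square/\chi^2$ then gives
$$\nabla_t\le\nabla_{s_M}+C\big(M^{-1/2}+\chi_t^3/V\big)\qquad(M\ge M_1,\ s_M\le t\le t^*),\tag{4.2}$$
where $C$ does not depend on $M$.

Take $t=t^*$ and $M$ large. Lemma 4.3 forces $\chi_{t^*}^3\ge cV$, which is (T). If $m\to\infty$, then (4.2) also shows that $\nabla_t\to1$ whenever $\chi_t=o(L)$. So Theorem 1.3 applies. ∎

## 5 Large clusters merge at multiplicative rates

From now on we assume (T) and (G). For disjoint sets, put
$$k(A,B)=\frac{V\,P(A,B)}{|A||B|}.$$

**Proposition 5.1.** *Fix $\varepsilon\le\varepsilon_0$ and $\eta>0$, and let $t=t(\varepsilon)$. Then*
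$$\max|k(A,B)-k(A',B')|\to0\quad\text{in probability},$$
*where the maximum is over $t$-clusters $A\ne B$ and $A'\ne B'$ of size at least $\eta L^2$.*

*Proof.* The largest cluster has size $O_{\mathbb P}(L^2)$. After decreasing $\eta$, it suffices to treat clusters of size between $\eta L^2$ and $L^2/\eta$, which we call large. Their expected number is bounded.

We first record an equidistribution estimate. Let $s,u$ lie in a bounded part of the window, and let $j\in\{0,1\}$. Apply (2.2), then Cauchy–Schwarz to the matrix entries, then (4.1). Uniformly in $B$,
$$\mathbb E^B\sum_{a\in\mathfrak C_u}|a|\,\|T_s^\perp P^j\mathbf 1_a\|^2\le\chi_u(V\square_u)^{1/2}\big(V\operatorname{tr}(T_s^\perp)^4\big)^{1/2}=o(L^5).\tag{5.1}$$

Condition on a large set $B$ being a $t$-cluster. Off $B$, the process is percolation with $B$ deleted. Take $w=(V/|B|)P\mathbf 1_B$ off $B$, so that $\phi(a)=k(a,B)$. Define
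$$F_s(B)=\frac1{(V\chi_s)^2}\,\mathbb E^B\sum_{a\ne a'\in\mathfrak C_s}|a|^2|a'|^2\,|\phi(a)-\phi(a')|.$$

For $s\le t$ and distinct $t$-clusters $A,A'$,
$$|A||A'|\,|\phi(A)-\phi(A')|\le\sum_{a\subset A,\,a'\subset A'}|a||a'|\,|\phi(a)-\phi(a')|,$$
where the sum is over $s$-clusters. So (2.6) and (2.8) give $F_t(B)\le K_1^2F_s(B)$.

Fix $R\ge1$ and a large $\ell$, and define $r<t$ by $\chi_r=\eta L/\ell$. Proposition 3.1 applies for large $n$, and the times $s$ in its average lie in a bounded part of the window. Since $\phi\ge0$,
$$|\phi(a)-\phi(a')|\le R\,\psi(a,a')+\phi(a)\mathbf 1_{\phi(a)>R}+\phi(a')\mathbf 1_{\phi(a')>R}.$$
Also $\chi_s|a||a'|/V=T_s(a,a')-T_s^\perp(a,a')$. By domination,
$$F_s(B)\le RI_s+\frac R{V\chi_s^2}\,\mathbb E^B\sum_{a\in\mathfrak C_s}|a|\,\|T_s^\perp\mathbf 1_a\|_1+2\nu_s(\phi\mathbf 1_{\phi>R}).\tag{5.2}$$

*The middle term.* We have $\|T_s^\perp\mathbf 1_a\|_1\le2\chi_s|a|$. By Lemma 2.4(a), clusters smaller than $\delta L^2$ contribute $O(\sqrt\delta L^5)$ to the expectation. The other clusters have expected total size $O(L^2/\delta)$. By (5.1) and Cauchy–Schwarz, they contribute $o(L^5)$. Since $\delta$ is arbitrary, the middle term tends to $0$ as $n\to\infty$.

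*The last term.* By Lemma 2.4(a), clusters with $|a|\le\chi_s^2/\sqrt R$ contribute at most $CR^{-1/4}$. The other clusters satisfy
$$|a|\,w(a)\,\mathbf 1_{\phi(a)>R}\le\frac{|a|\,w(a)^2}{\sqrt R\,\chi_s^2}.$$
By (2.2), their contribution to $\nu_s(\phi\mathbf 1_{\phi>R})$ is at most
$$\frac{\|T_sw\|^2}{\sqrt R\,V\chi_s^2}\le\frac1{\sqrt R}\Big(1+\frac{V\,\|T_s^\perp P\mathbf 1_B\|^2}{|B|^2\chi_s^2}\Big).$$
By (5.1), the expected sum of the last fraction over large $t$-clusters $B$ tends to $0$.

Now average (5.2) over $s$. Let $n\to\infty$, then $\ell\to\infty$, then $R\to\infty$. This gives
$$\mathbb E\sum_{B\in\mathfrak C_t\text{ large}}F_t(B)\to0.$$
Hence the sum of $|k(A,B)-k(A',B)|$ over triples of distinct large clusters tends to $0$ in mean. The function $k$ is symmetric, and any pair can be changed into any other by replacing one member at most twice. ∎

## 6 Convergence of the components

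### 6.1 Comparison with the multiplicative graph

Let $\varepsilon=\varepsilon_n\to0$ and $s=t(\varepsilon)$. Let $\mathcal F_s$ be the information available at time $s$. Call an $s$-cluster a *blob* if it has at least $\varepsilon^8L^2$ vertices.

By (4.1) and Proposition 5.1, we can let $\varepsilon$ decrease so slowly that $\varepsilon^{10}L\to\infty$, that
$$V\square_s\le2\chi_s^4,\tag{6.1}$$
and that, for some $\mathcal F_s$-measurable $k_*\ge0$, with probability tending to one,
$$|k(a,b)-k_*|\le\varepsilon^{20}\quad\text{for all blobs }a\ne b.\tag{6.2}$$

Define $\alpha$ by $\alpha^3=\mathbb E|\mathcal K_s(x)|^2/\chi_s^3$. By (2.2), $\alpha\le1$. Lemma 2.4(a) gives $\chi_s\le C\sqrt j+\alpha^3\chi_s^3/j$ for all $j>0$. Taking $j=(\chi_s/2C)^2$ shows that $\alpha\ge c$.

Give the blob $a$ the weight $x_a=\alpha|a|/L^2$. By (2.2), (2.5) and Lemma 2.4(a),
$$\sigma_2=\alpha^2\varepsilon+O_{\mathbb P}(\varepsilon^{5/2}),\qquad\sigma_3=\alpha^6\varepsilon^3+O_{\mathbb P}(\varepsilon^{9/2}),\qquad\max_ax_a=o_{\mathbb P}(\varepsilon^{5/3}).\tag{6.3}$$
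The last bound uses $\mathbb E\sigma_{10}\le C\varepsilon^{17}$. So the weights satisfy the conditions of Theorem 2.1 in probability, with $\eta_0=1/10$ and $r_0=9$.

For $t$ in the window, let $H_t$ be the multigraph on the blobs that has one edge for each ring in $(s,t]$ between distinct blobs. Given $\mathcal F_s$, its edge multiplicities are independent Poisson variables with means $(t-s)P(a,b)$. Put
$$q_t=k_*L(t-s)/\alpha^2.$$
We have $t-s=O(1/(\varepsilon L))$, and the blobs have total size $O_{\mathbb P}(\varepsilon^{-7}L^2)$. By (6.2),
$$\sum_{a\ne b}\big|(t-s)P(a,b)-q_tx_ax_b\big|=O_{\mathbb P}(\varepsilon^5).$$
Thus $H_t$ can be coupled to equal the multiplicative graph with parameter $q_t$, with probability tending to one.

A *chain* is a sequence $a_0,e_1,a_1,\dots,e_j,a_j$ of distinct $s$-clusters $a_i$ and rings $e_i$ in $(s,t]$, where $e_i$ joins $e_i^-\in a_{i-1}$ to $e_i^+\in a_i$. It joins each vertex of $a_0$ to each vertex of $a_j$.

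Let $N_t$ count the pairs of vertices joined by a chain that contains a cluster other than a blob. Condition on that cluster and apply BK to the two halves of the chain, as in (2.6). This gives
$$\mathbb EN_t\le g(s,t)^2\,V\,\mathbb E\big[|\mathcal K_s(x)|;\,|\mathcal K_s(x)|<\varepsilon^8L^2\big]\le C\varepsilon^2L^4.\tag{6.4}$$

Regard the components of $H_t$ as vertex sets. The sums of squared sizes of the $t$-clusters and of these components differ by at most $N_t$. By [Ald, Lemma 17], the two ordered size vectors are at $\ell^2$ distance $o_{\mathbb P}(L^2)$. Moreover, if $A'$ is the largest component of $H_t$ inside the $t$-cluster $A$, then
$$\sum_A|A|(|A|-|A'|)\le N_t.\tag{6.5}$$

**Lemma 6.1.** *The variables $\xi_n=q_{t_0}-1/\sigma_2$ are tight. Also $k_*-\bar k\to0$ in probability, where $\bar k=1/(\chi_s(t_0-s))$ is bounded away from $0$ and $\infty$.*

*Proof.* At time $t_0$, the variable $|\mathcal C_1|/L^2$ is tight in $(0,\infty)$. The upper bound follows from $\chi_{t_0}=\varepsilon_0L$. For the lower bound, repeat the computation of $\sigma_2$ in (6.3) at time $t(\delta)$. It gives a cluster of size at least $\delta^8L^2$ with probability $1-O(\delta^3)$.

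The multiplicative graph is monotone in $q$. Comparing with $q=1/\sigma_2\pm A$ for large $A$, Theorem 2.1 shows that $\xi_n$ is tight. Hence $q_{t_0}\sigma_2\to1$ in probability, and (6.3) gives $k_*/\bar k\to1$. The bounds on $\bar k$ follow from (2.8). ∎

Consequently,
$$t=t_0+\frac{\alpha^2\lambda+o(1)}{\bar kL}\qquad\text{implies}\qquad q_t-\frac1{\sigma_2}=\lambda+\xi_n+o_{\mathbb P}(1).\tag{6.6}$$

### 6.2 Distances

Write $d_H(u,v)$ for the distance in $H_t$ between the blobs containing $u$ and $v$.

**Lemma 6.2.** *There is an $\mathcal F_s$-measurable $\bar X\ge0$ with the following property. For every $t$ in the window and every $\delta>0$, all but $o_{\mathbb P}(L^4)$ of the pairs connected at time $t$ have $d_H(u,v)<\infty$ and*
$$|d_t(u,v)-\bar X\,d_H(u,v)|\le\delta L.$$

*Proof.* The *length* of a chain with $j$ steps is $\sum_{i=1}^{j-1}X_i$, where $X_i=d_s(e_i^+,e_{i+1}^-)$. Let $D$ be the largest diameter of an $s$-cluster. By (6.3) and Lemma 2.4(d), $D=O_{\mathbb P}(\varepsilon^{2/3}L)$. Fix $R\ge1$.

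*Step 1: chains obey a law of large numbers.* Given $\mathcal F_s$, sample i.i.d. blobs $a_i$ with law $x_a^2/\sigma_2$. Given these, choose each $e_i$ independently and uniformly among the edges from $a_{i-1}$ to $a_i$. If the two blobs coincide or are not adjacent, use a uniform pair in $a_{i-1}\times a_i$ instead.

The resulting sequence $(X_i)$ is stationary, 2-dependent and bounded by $D$. Let $\bar X$ be its mean, which does not depend on $t$.

Call a chain of blobs *deviant* if it has $j\le R/\varepsilon$ steps and its length differs from $j\bar X$ by more than $\delta L/2$. Given $H_t$, the rings lie on independent uniform edges between the relevant blobs. We may therefore count deviant chains in the multiplicative graph.

Drop the requirement that the blobs be distinct, and apply Chebyshev's inequality. The conditional expected number of vertex pairs joined by a deviant chain is at most
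$$\frac{L^4}{\alpha^2}\sum_{j\le R/\varepsilon}\sigma_2(q_t\sigma_2)^j\,\frac{CjD^2}{\delta^2L^2}=O_{\mathbb P}(\varepsilon^{1/3}L^4).$$
Here we used $q_t\sigma_2=1+O_{\mathbb P}(\varepsilon)$.

*Step 2: geodesics are close to chains.* For each connected pair $u,v$, choose a geodesic $\pi$ as a function of the set of $t$-open edges. Given that set, each edge of $\pi$ is $s$-closed with probability at most $(t-s)/t$. By (2.3), the expected number of pairs whose geodesic has more than $R/\varepsilon$ such edges is $O(L^4/R)$.

The $s$-closed edges cut $\pi$ into segments. Erasing loops from the sequence of $s$-clusters visited by $\pi$ produces a chain. To bound its length, define a *bridge* to be a simple $s$-open path that joins two different segments and has no interior vertex on $\pi$. A bridge shares no edge with $\pi$.

The segments within one $s$-cluster can be linked by a spanning tree of bridges. So the length of the chain is at most $d_t(u,v)+Y(u,v)$, where $Y(u,v)$ is the total length of the chosen bridges.

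Consider a vertex $z$ on a chosen bridge from $y$ to $y'$, with $y$ earlier on $\pi$. Let $xx'$ be the first $s$-closed edge of $\pi$ after $y$. The following occur disjointly:

- $xx'$ opens in $(s,t]$;
- $y\leftrightarrow x$, $y\leftrightarrow z$ and $z\leftrightarrow y'$ at time $s$;
- $u\leftrightarrow y$, $x'\leftrightarrow y'$ and $y'\leftrightarrow v$ at time $t$.

Distinct chosen bridges have distinct pairs $(y,y')$. By the BK–Reimer inequality, Hölder's inequality and (6.1),
$$\sum_{u,v}\mathbb EY(u,v)\le\chi_t^2(t-s)V\operatorname{tr}(T_s^3PT_t)\le\chi_t^2(t-s)(V\square_s)^{3/4}(V\square_t)^{1/4}\le C\varepsilon^2L^5.$$
So $Y(u,v)\le\delta L/2$ for all but $o_{\mathbb P}(L^4)$ pairs.

*Step 3: conclusion.* Discard the exceptional pairs above and those counted by $N_t$. For a remaining pair, the chain of Step 2 consists of blobs and has $j$ steps, where $d_H(u,v)\le j\le R/\varepsilon$. It is not deviant, so
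$$d_t(u,v)\ge j\bar X-\delta L\ge\bar Xd_H(u,v)-\delta L.$$
A shortest chain in $H_t$ is not deviant either, so
$$d_t(u,v)\le\bar Xd_H(u,v)+\delta L/2+R/\varepsilon+2D.$$
The last two terms are $o_{\mathbb P}(L)$. Finally let $R\to\infty$. ∎

Put $\rho_n=\bar X/(\sigma_2L)$. Take two uniform points of $\mathcal C_1$ at time $t_0$. Their distance divided by $L$ is tight in $(0,\infty)$, by (2.3) and Lemma 2.4(b). The same holds for $\sigma_2d_H$, by Theorem 2.1, Lemma 6.1 and (6.5). So $\rho_n$ is tight in $(0,\infty)$.

Pass to a subsequence along which $(\xi_n,\rho_n)\to(\xi,\rho)$ in law, and take $t$ as in (6.6). Apply Theorem 2.1 conditionally on $\mathcal F_s$. The limiting masses are distinct, so (6.5) matches the $i$th largest cluster with the $i$th largest component of $H_t$, up to $o_{\mathbb P}(L^2)$ vertices. With Lemma 6.2 we obtain the following.

**(∗)** *The masses $\alpha|\mathcal C_i|/L^2$ converge in $\ell^2$ and, jointly, the spaces $(\mathcal C_i,\,d_t/L,\,\alpha L^{-2}|\cdot|)$ converge in the product GP topology. Given $(\xi,\rho)$, the limit has the law of $\mathbf M_{\lambda+\xi}$ with distances multiplied by $\rho$.*

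The law of $(\xi,\rho)$ does not depend on $\lambda$.

### 6.3 Position in the critical window

**Lemma 6.3.** *The variables $\xi$ and $\rho$ are almost surely constant.*

*Proof.* Write $(M_i,d_i,\mathfrak m_i)$ for the components of $\mathbf M_\lambda$. For $z\ge0$, put
$$\kappa(\lambda,z)=\mathbb E\sum_i\iint e^{-zd_i}\,d\mathfrak m_i\,d\mathfrak m_i.$$

In $G(n,p)$ with $np<1$, the expected number of vertices at distance $j$ from a given vertex is at most $(np)^j$. By [JL, Theorem 1.1], the deficits in these bounds sum to $O(n^{-1}(1-np)^{-4})$. Sum against $n^{-1/3}e^{-zjn^{-1/3}}$ and pass to the limit, using (2.5) for uniform integrability. Uniformly in $z\ge0$,
$$\kappa(\lambda,z)=\frac1{z-\lambda}+O(\lambda^{-4})\qquad\text{as }\lambda\to-\infty.\tag{6.7}$$

Now take $t$ as in (6.6) with $\lambda<0$, and consider
$$\alpha^2L^{-4}\sum_{u\leftrightarrow v}e^{-zd_t(u,v)/L}.$$
This is a sum of increasing functions of clusters. By (2.2), (2.5) and (2.8), its variance is at most $C(\chi_t/L)^5\le C|\lambda|^{-5}$.

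By (∗), it converges in law to a variable with conditional mean $\kappa(\lambda+\xi,z\rho)$ given $(\xi,\rho)$. Fatou's lemma gives
$$\operatorname{Var}\Big(\lambda^2\big(\kappa(\lambda+\xi,z\rho)-|\lambda|^{-1}\big)\Big)\le C/|\lambda|.$$
By (6.7), the variable inside converges almost surely to $\xi-z\rho$ as $\lambda\to-\infty$. So $\xi-z\rho$ is constant. Take $z=0$ and $z=1$. ∎

### 6.4 Proof of Theorem 1.3

Every subsequential limit of $(\xi_n,\rho_n)$ is deterministic. Hence $\xi_n$ and $\rho_n$ are within $o_{\mathbb P}(1)$ of their medians $\bar\xi_n$ and $\bar\rho_n$. Put
$$t_c=t_0-\frac{\alpha^2\bar\xi_n}{\bar kL},\qquad p_n=p(t_c),\qquad\alpha_n=\alpha,\qquad\beta_n=\frac1{\bar\rho_n},\qquad\vartheta_n=\frac{\alpha^2p'(t_c)}{\bar k\,p(t_c)}.$$
We have $p'(t)/p(t)=1/(m(e^{t/m}-1))$, and $t_c$ is bounded away from $0$ and $\infty$. So the last three sequences are bounded away from $0$ and $\infty$.

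With these choices, (∗) gives convergence of the sizes to $\mathbf Z_\lambda$. It also gives convergence of the components to $\mathbf M_\lambda$ in the product GP topology.

*The GHP topology.* A ball of radius $\lfloor\delta L\rfloor$ in $\mathcal C_i$ is either all of $\mathcal C_i$ or is covered by Lemma 2.4(d). So the lower mass bound of Section 2.1 holds, and the convergence holds in the product GHP topology.

It remains to bound the $\ell^4$ tails of the masses and diameters. For the masses, this follows from convergence in $\ell^2$. On the event in Lemma 2.4(d), clusters $A$ with $|A|\le\eta L^2/2$ satisfy
$$(\operatorname{diam}A/L)^4\le\big(|A|/(\eta L^2)\big)^{8/5}.$$
By Lemma 2.4(a),
$$\mathbb E\sum_{A:\,|A|\le\delta L^2}(|A|/L^2)^{8/5}\le C\delta^{1/10}.$$
The number of clusters larger than $\delta L^2$ is tight, so the tails are uniformly small in probability. This proves the first assertion.

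*Unit constants.* Suppose that $\nabla\to1$ whenever $\chi=o(L)$, and work in that range. Since $\operatorname{tr}T=1$,
$$\operatorname{tr}\big((T-I)^2(T+2I)\big)=\nabla-1\to0.$$
By Cauchy–Schwarz, $\operatorname{tr}|T^3-I|\to0$. Each entry of an invariant symmetric matrix $X$ is at most $\operatorname{tr}|X|$ in absolute value. So the entries of $T^3-I$ tend to $0$ uniformly. In particular $m\to\infty$.

This small triangle bound is the only input to the proof of [BBN, Lemma 3.7], which gives $\mathbb E|\mathcal K_s(x)|^2\sim\chi_s^3$. Thus $\alpha\to1$.

Russo's formula with (2.1) and (2.2) gives
$$\dot\chi\ge\chi^2\big(1-\operatorname{tr}(PT^3)\big)=(1-o(1))\chi^2.$$
Integrate this up to $t(\sqrt\varepsilon)$ and use (2.8) beyond. We get $t_0\to1$ and $\bar k\to1$, so $\vartheta_n\to1$.

To identify $\beta_n$, consider
$$\chi_t^{-2}\sum_y\mathbb E[d_t(x,y);x\leftrightarrow y].$$
This is at most $1$ by (2.3). It is at least $t\dot\chi_t/\chi_t^2$, because a geodesic contains every pivotal edge. So it tends to $1$ as $n\to\infty$ and then $\lambda\to-\infty$.

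For fixed $\lambda$, take a subsequence with $\bar\rho_n\to\rho$. By (2.3) and (2.5), the expectations converge, and the limit of the ratio is $\rho$ times its limit for the complete graph. The same two bounds apply to the complete graph. Hence $\rho=1$, and $\beta_n\to1$.

Finally, (2.5) gives $\chi_p/L\to\kappa(\lambda,0)$, which is strictly increasing in $\lambda$ [BBN, Section 4.4]. So $p$ may equally be defined by $\chi_p=\kappa(\lambda,0)V^{1/3}$. ∎
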